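\documentclass[11pt,a4paper]{amsart}
\usepackage[T1]{fontenc}
\usepackage{lmodern,amsmath,amssymb,amsthm,mathtools}
\usepackage[margin=1in]{geometry}
\usepackage[hidelinks]{hyperref}
\allowdisplaybreaks[2]
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\eps}{\varepsilon}
\newcommand{\dd}{\,\mathrm d}
\newcommand{\ii}{\mathrm i}
\newcommand{\Imn}{\operatorname{Im}}
\newcommand{\Ren}{\operatorname{Re}}
\newcommand{\BB}{\mathcal B}
\newcommand{\EE}{\mathcal E}
\newcommand{\OO}{\mathcal O}
\newcommand{\cS}{\mathcal S}
\newcommand{\ul}{u_{\mathrm{lin}}}
\newcommand{\vin}{v^{\mathrm{in}}}
\newcommand{\vout}{v^{\mathrm{out}}}

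\title[Soliton resolution below twice the ground-state amplitude]
{Soliton resolution below twice the ground-state amplitude for the
three-dimensional radial energy-critical NLS}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{35Q55, 35B40, 35B44, 35B45}
\keywords{nonlinear Schr\"odinger equation, soliton resolution,
ground state, type II blowup, Morawetz estimates}

\begin{document}
\raggedbottom
\begin{abstract}
We study radial solutions of the three-dimensional focusing
energy-critical nonlinear Schr\"odinger equation that remain bounded in
$\dot H^1$. We prove that such a solution resolves into a free wave and
finitely many decoupled ground states, continuously in time and in the
energy norm, if and only if the amplitude $\sup_x|x|^{1/2}|u|$ of its
nonradiative part is asymptotically less than twice that of the ground
state. The criterion covers global and finite-time blowup solutions and
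places no restriction on the energy or on the number of bubbles. In
particular, soliton resolution holds whenever the kinetic energy stays
below three times that of the ground state. The main ingredient is a
third-order Morawetz identity whose principal form vanishes on every
ground state and is coercive up to the stated amplitude. To use it in
the energy space, we mollify the solution in time at a scale depending
on the distance to the origin. This yields a scale-invariant bound for
the total time oscillation of the solution, from which the resolution
follows without modulation analysis or spectral theory.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}\label{sec:intro}

\subsection{The main result}
This paper concerns large radial solutions of
\begin{equation}\label{eq:nls}
 (\ii\partial_t+\Delta)u=-F(u),\qquad F(u)\coloneqq|u|^4u,\qquad
 u(0)=u_0\in\dot H^1(\R^3).
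\end{equation}
Solutions are taken in the class of Cazenave and Weissler \cite{CW}:
they are continuous in $\dot H^1$ and belong to $L^{10}_{t,x}$ on compact
time intervals. We denote the forward maximal lifespan by $[0,T_+)$.
The energy $E(u)\coloneqq\frac12\|\nabla u\|_2^2-\frac16\|u\|_6^6$ is
conserved. The nonzero radial stationary solutions are the ground states
$e^{\ii\theta}W_\lambda$, where
\[
 W(x)\coloneqq\Bigl(1+\frac{|x|^2}{3}\Bigr)^{-\frac12},\qquad
 W_\lambda(x)\coloneqq\lambda^{-\frac12}W\Bigl(\frac x\lambda\Bigr).
\]
Set $G\coloneqq\|\nabla W\|_2^2=\|W\|_6^6=\frac{3\sqrt3\pi^2}{4}$, so that
$E(W)=\frac G3$.

Solutions below the energy and gradient thresholds of $W$ scatter
\cite{KM,SZ}. Beyond these thresholds, the soliton resolution conjecture
predicts that a radial solution which is bounded in $\dot H^1$ splits
into a free wave and ground states at well-separated scales. We show
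that this is decided by a single scale-invariant quantity, the
\emph{amplitude}
\[
 \|\phi\|_*\coloneqq\sup_{x\ne0}|x|^{\frac12}|\phi(x)|,
 \qquad \|W\|_*=(3/4)^{\frac14}.
\]
It is finite for every radial $\phi\in\dot H^1$. Define the self-similar
scale by $\ell(t)\coloneqq\sqrt t$ if $T_+=\infty$, and by
$\ell(t)\coloneqq\sqrt{T_+-t}$ if $T_+<\infty$.

\begin{theorem}\label{thm:main}
Let $u$ be a radial solution of \eqref{eq:nls} such that
\begin{equation}\label{eq:bounded}
 \sup_{0\le t<T_+}\|\nabla u(t)\|_2<\infty.
\end{equation}
Then $e^{-\ii t\Delta}u(t)$ has a weak limit $u_+$ in $\dot H^1$ as
$t\to T_+$. With $\ul(t)\coloneqq e^{\ii t\Delta}u_+$, the following are
equivalent.
\begin{enumerate}
\item[(i)] $\displaystyle\limsup_{t\to T_+}\|u(t)-\ul(t)\|_*<2\|W\|_*$.
\item[(ii)] There are an integer $J\ge0$ and continuous functions
$\theta_j(t)\in\R$ and $\lambda_j(t)>0$, $1\le j\le J$, such that, with
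$\lambda_{J+1}\coloneqq\ell$,
\begin{equation}\label{eq:resolution}
 \lim_{t\to T_+}\biggl(\Bigl\|u(t)-\ul(t)
   -\sum_{j=1}^Je^{\ii\theta_j(t)}W_{\lambda_j(t)}\Bigr\|_{\dot H^1}
   +\sum_{j=1}^J\frac{\lambda_j(t)}{\lambda_{j+1}(t)}\biggr)=0.
\end{equation}
\end{enumerate}
\end{theorem}

If $T_+<\infty$, then $\ul(t)$ may be replaced by the fixed profile
$u^*\coloneqq e^{\ii T_+\Delta}u_+$, and $J\ge1$ by the local theory.
If $T_+=\infty$, the case $J=0$ is scattering. Neither the radiation nor
the remainder is assumed to be small, and no decay or regularity beyond
$\dot H^1$ is required. The following conditions do not involve $\ul$.

\begin{corollary}\label{cor:main}
A radial solution of \eqref{eq:nls} admits the resolution
\eqref{eq:resolution} in each of the following cases, the upper limits
being taken as $t\to T_+$:
\begin{enumerate}
\item[(a)] \eqref{eq:bounded} holds and $\limsup\|u(t)\|_*<2\|W\|_*$;
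\item[(b)] $\limsup\|\nabla u(t)\|_2^2<\frac{32}{3\pi}\|\nabla W\|_2^2$,
where $\frac{32}{3\pi}>3.39$;
\item[(c)] $E(u)\le5E(W)$ and $\limsup\|u(t)\|_6^6\le5\|W\|_6^6$.
\end{enumerate}
\end{corollary}

\begin{remark}
Theorem~\ref{thm:main} gives a gap in the possible dynamics. For every
radial solution satisfying \eqref{eq:bounded},
\[
 \limsup_{t\to T_+}\frac{\|u(t)-\ul(t)\|_*}{\|W\|_*}
 \in\{0\}\cup\{1\}\cup[2,\infty).
\]
Part (a) of the corollary also gives a sharp scattering criterion: such a
solution is global and scatters if $\limsup\|u(t)\|_*<\|W\|_*$.
\end{remark}

\begin{remark}
There are no radial breathers of amplitude less than $2\|W\|_*$. Indeed,
suppose that $u$ is radial, $u(t+T)=e^{\ii\gamma}u(t)$, and
$\sup_t\|u(t)\|_*<2\|W\|_*$. Applying Proposition~\ref{prop:morawetz}
over a large number of periods shows that $u$ is stationary.
\end{remark}

Theorem~\ref{thm:main} does not prove the full conjecture. It assumes
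radial symmetry, and we do not know whether a bounded radial solution can
violate (i). The theorem reduces the radial conjecture to exactly this
question.

\subsection{Previous results and the rigidity problem}
Kenig and Merle \cite{KM} proved scattering below the ground state for
radial data in dimensions three to five. The symmetry assumption was
removed by Killip--Visan \cite{KV} for $d\ge5$, by Dodson \cite{Dodson}
for $d=4$, and recently by Su--Zhao \cite{SZ} for $d=3$.
Duyckaerts--Merle \cite{DM} studied radial solutions of energy $E(W)$;
see Chen--Wang \cite{CWang} and Ma--Miao--Yang--Zhang--Zheng \cite{MMYZZ}
for recent progress at this energy, including nonradial data.
Nakanishi--Roy \cite{NR} treated radial solutions with energy slightly
larger than $E(W)$. Solutions of the form \eqref{eq:resolution} with
$J=1$ and a nonconstant scale were constructed by Ortoleva--Perelman
\cite{OP} for $T_+=\infty$, and by Schmid \cite{Schmid} and Kim
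\cite{Kim} for $T_+<\infty$. The classification results above are
confined to energies below, at, or near $E(W)$. The resolution problem
itself is described as open in \cite{JLX}.

For the radial energy-critical wave equation, Duyckaerts, Kenig and Merle
first proved resolution near the ground state \cite{DKM1} and then for
all bounded solutions in dimension three \cite{DKM2}. Jendrej--Lawrie
\cite{JL} treated all dimensions $d\ge4$. For the dissipative
Ginzburg--Landau flow, see \cite{Yin}. A basic tool for these equations
is an identity controlling $\iint|\partial_tu|^2$: a virial identity for
the wave equation, and the energy identity for the dissipative flow. It
forces limiting profiles to be stationary.

The usual virial identity for \eqref{eq:nls} controls only the time
average of $\|\nabla u\|_2^2-\|u\|_6^6$. This quantity has a sign below
the ground state, which is the source of rigidity in
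\cite{KM,KV,Dodson,SZ}. Above the ground state it changes sign, so it does
not exclude solutions that oscillate without radiating. The same
obstruction appears for subcritical equations, where Tao \cite{Tao}
separated large radial solutions into radiation and a weakly bound part
that is not known to consist of solitons. We obtain the missing control
of $\partial_tu$ from an identity of higher order.

\subsection{Outline of the proof}
\paragraph{\textbf{\upshape A third-order identity.}}
Put $v=ru$, $\rho=|v|^2$, and $p=\Imn(\bar v v_r)$. We multiply the
equation for $v$ by $\ii(r\partial_r-\frac12)v_t$. Because the equation is
energy-critical, every term linear in $v_t$ is a total derivative. What
remains is the time integral of
\[
 \BB(v)=\int_0^\infty\Bigl(|v_t|^2+\frac{4\rho\,p\,p_r}{r^3}\Bigr)\dd r.
\]
Multipliers containing $v_t$ are familiar from the modified energy method;
see, for example, \cite{PTV}. Here the continuity equation
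$\rho_t=-2p_r$ shows that the second term of $\BB$ is also quadratic in
$v_t$. Thus $\BB$ vanishes on all ground states at once, and there is no
need to choose their scales or phases.

\paragraph{\textbf{\upshape Coercivity.}}
The second term of $\BB$ has no sign, but it is positive when $\rho/r$ is
constant. Comparing $\rho/r$ with the best constant gives
\[
 \BB(v)\ge\Bigl(1-\frac{\|u\|_*^4}{12}\Bigr)\int_0^\infty|v_t|^2\dd r.
\]
Since $(2\|W\|_*)^4=12$, this explains the threshold in
Theorem~\ref{thm:main}.

\paragraph{\textbf{\upshape Truncation in time frequency.}}
The identity cannot be applied directly, since $v_t$ need not be locally
square integrable even for a free wave of finite energy. Su and Zhao
\cite{SZ} apply their Morawetz identity to a spatial frequency truncation
of the solution and absorb the errors on finite intervals, with a cutoff
independent of the interval. We follow this general plan, but a spatial
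truncation is unsuitable here because it does not preserve $W$. Instead,
at radius $r$ we retain the time frequencies $|\tau|\lesssim\Lambda r^{-2}$.
This operation fixes every stationary solution, so all errors are
controlled by the time oscillation of $v$. At the discarded frequencies,
the equation is a perturbation of a constant-coefficient ordinary
differential equation in $r$. Solving it gains a factor
$\Lambda^{-\frac12}$, up to radiation bounded by the energy norm. We obtain
\[
 \int_{\R^3}\iint_{|t-s|\le|x|^2}
   \frac{|u(t,x)-u(s,x)|^2}{|x|^6}\dd t\dd s\dd x\lesssim1,
\]
uniformly in the time interval.

\paragraph{\textbf{\upshape The resolution.}}
This bound makes every concentration limit of $u$ stationary, along every
sequence of times. The forward and backward Duhamel formulas, applied to
outgoing and incoming waves as in \cite{Tao,KTV}, show that $u-\ul$ has no
energy at or beyond the self-similar scale. Energy conservation and the
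usual virial identity then remove the remaining dispersed energy.

\subsection{Organization and notation}
Section~\ref{sec:reduction} constructs the free wave, states the spacetime
estimate, and proves the multiplier identity. Coercivity is established in
Section~\ref{sec:coercivity}. Sections~\ref{sec:high} and~\ref{sec:errors}
treat the high time frequencies and complete the spacetime estimate.
Section~\ref{sec:resolution} proves the main results.

Throughout, $B$ is an upper bound for $\|\nabla u(t)\|_2$. Implicit
constants and the constants $C$ may depend on $B$ and on the parameter
$\alpha$ of Proposition~\ref{prop:morawetz}; other dependence is shown by
a subscript. For functions of $(t,r)\in\R\times(0,\infty)$, we write
$\|\cdot\|$ for the $L^2(\dd t\dd r)$ norm and $\langle\cdot,\cdot\rangle$
for the associated real inner product. A hat denotes the Fourier transform
in time,
\[
 \widehat w(\tau,r)\coloneqq(2\pi)^{-\frac12}
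 \int_\R e^{-\ii t\tau}w(t,r)\dd t.
\]
Fix an even $\varphi\in C_c^\infty([-2,2])$ with $0\le\varphi\le1$ and
$\varphi=1$ on $[-1,1]$. The spatial multiplier $P_{\le N}$ has symbol
$\varphi(|\xi|/N)$. On the line, $P_N^\pm$ denotes the restriction of
$P_{\le N}-P_{\le N/2}$ to $\pm\xi>0$.

We use the following standard facts from the local theory; see
\cite{Cazenave,CKSTT,KM}. On a compact subinterval $I$ of the lifespan,
the solution depends continuously on its data in $C(I;\dot H^1)$. Schwartz
data give solutions that are smooth in time with values in the Schwartz
space. A solution that converges strongly in $\dot H^1$ at a finite time
can be continued beyond that time.

\section{Reduction to a spacetime estimate}\label{sec:reduction}
We first collect the consequences of \eqref{eq:bounded} that require no
amplitude condition. We then state the estimate on which the theorem rests
and derive the identity behind it.

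\subsection{Radial bounds and the free wave}
For radial $\phi\in\dot H^1(\R^3)$ and $R\ge0$,
\begin{equation}\label{eq:strauss}
 4\pi R|\phi(R)|^2\le\int_{|x|\ge R}|\nabla\phi|^2\dd x
 =4\pi\Bigl(\int_R^\infty|(r\phi)_r|^2\dd r+R|\phi(R)|^2\Bigr),
\end{equation}
where $R|\phi(R)|^2$ is interpreted as zero at $R=0$. We also have
\begin{equation}\label{eq:star}
 \|\phi\|_*^4\le\frac1{2\pi}\|\phi\|_6^3\|\nabla\phi\|_2,\qquad
 \|\phi\|_6^6\le4\|\phi\|_*^4\|\nabla\phi\|_2^2.
\end{equation}
The first inequality is $\sup|w|^4\le2\int|w|^3|w'|$ for
$w(\sigma)=e^{\sigma/2}\phi(e^\sigma)$, and the second follows from Hardy's
inequality.

For a radial solution $u$, the function $v\coloneqq ru$ satisfies
\begin{equation}\label{eq:v}
 \ii v_t+v_{rr}+f(v)=0,\qquad f(v)\coloneqq r^{-4}|v|^4v,\qquad v(t,0)=0.
\end{equation}
When applying spatial multipliers, we extend $v$ and $f(v)$ as odd
functions of $r$, the latter in the principal value sense. The gradient
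bound gives
\begin{equation}\label{eq:basic}
 \begin{gathered}
 |v|\lesssim r^{\frac12},\qquad
 \|v_r(t)\|_{L^2_r}+\|r^{-1}v(t)\|_{L^2_r}\lesssim1,\\
 |f(v)|\lesssim r^{-\frac32},\qquad
 |\partial_rf(v)|\lesssim r^{-2}(|v_r|+r^{-1}|v|).
 \end{gathered}
\end{equation}
Since $u_t$ is bounded in $\dot H^{-1}$, interpolation gives
$\|u(t)-u(s)\|_2\lesssim|t-s|^{\frac12}$. The inequality
$\|w\|_\infty^2\le2\|w\|_2\|w_r\|_2$ on the half-line then yields
\begin{equation}\label{eq:holder}
 |v(t,r)-v(s,r')|\lesssim|t-s|^{\frac14}+|r-r'|^{\frac12}.
\end{equation}

The next lemma says that an outgoing wave is affected only weakly by the
future nonlinearity, and an incoming wave only weakly by the past
nonlinearity.

\begin{lemma}\label{lem:inout}
Let $v$ be a function of $r$ satisfying \eqref{eq:basic}. Suppose that
$N>0$, $s\ge0$, $R\ge-\frac12Ns$, and $D\coloneqq R+Ns\ge N^{-1}$. Then
\[
 \|\partial_rP_N^\pm e^{\mp\ii s\partial_r^2}f(v)\|_{L^2(R,\infty)}
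 \lesssim D^{-2}.
\]
\end{lemma}
\begin{proof}
Set $\chi(r)=\varphi(4r/D)$. By \eqref{eq:basic},
$\|\partial_r((1-\chi)f(v))\|_2\lesssim D^{-2}$, which controls the
contribution of $(1-\chi)f(v)$.

Let $\mathcal K$ be the convolution kernel of
$\partial_rP_N^\pm e^{\mp\ii s\partial_r^2}$. For $r>R$ and
$|r'|\le\frac D2$, the phase in the integral defining $\mathcal K(r-r')$
has $\xi$-derivative
\[
 r-r'+2s|\xi|\ge r-R+\tfrac D2.
\]
Since $Ns\le2D$, repeated integration by parts gives
$|\mathcal K'(r-r')|\lesssim N^3[N(r-R+D)]^{-10}$. As $\chi f(v)$ is odd,
\[
 |\mathcal K*(\chi f(v))(r)|
 \lesssim N^3[N(r-R+D)]^{-10}\int_0^Dr'|f(v)|\dd r'.
\]
The last integral is $O(D^{\frac12})$. The norm in $L^2(R,\infty)$ is
therefore $O(D^{-2}(ND)^{-7})$.
\end{proof}

\begin{proposition}\label{prop:radiation}
Under \eqref{eq:bounded}, the weak limit $u_+$ exists. The function
$h\coloneqq u-\ul$ satisfies
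\begin{equation}\label{eq:duhamel}
 \begin{aligned}
 h(t)&=e^{\ii t\Delta}(u_0-u_+)+\ii\int_0^te^{\ii(t-s)\Delta}F(u(s))\dd s\\
 &=-\ii\lim_{T\to T_+}\int_t^Te^{\ii(t-s)\Delta}F(u(s))\dd s,
 \end{aligned}
\end{equation}
where the limit is weak in $\dot H^1$. For every $\Gamma>0$, as $t\to T_+$,
\begin{equation}\label{eq:lin-small}
 \int_{|x|\le\Gamma\ell(t)}\bigl(|\nabla\ul|^2+|\ul|^6\bigr)\dd x
 +\sup_{|x|\le\Gamma\ell(t)}|x|^{\frac12}|\ul|\longrightarrow0.
\end{equation}
If $T_+=\infty$, then also $\|\ul(t)\|_6+\|\ul(t)\|_*\to0$.
\end{proposition}
\begin{proof}
The curve $e^{-\ii t\Delta}u(t)$ is bounded in $\dot H^1$ and Lipschitz
in $\dot H^{-1}$, so it converges weakly when $T_+<\infty$. Suppose
$T_+=\infty$, and fix $N>0$ and $R\in\R$. By Lemma~\ref{lem:inout}, the
time derivative of $\partial_rP_N^+e^{-\ii t\partial_r^2}v(t)$ is
$O_{N,R}(t^{-2})$ in $L^2(R,\infty)$ for large $t$. This function thus
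converges in $L^2_{\rm loc}$. By oddness the same is true with $P_N^-$.
Boundedness in $\dot H^1$ now gives the weak limit, and \eqref{eq:duhamel}
follows from Duhamel's formula.

By \eqref{eq:strauss} and density, it suffices to check the remaining
claims for Schwartz $u_+$. If $T_+<\infty$, they follow from
$\ell(t)\to0$. If $T_+=\infty$, use
$|\ul|+|\nabla\ul|\lesssim_{u_+}t^{-\frac32}$,
$\|\ul\|_6\lesssim_{u_+}t^{-1}$, and \eqref{eq:star}.
\end{proof}

\subsection{The oscillation estimate}
For a time interval $I$, define the scale-invariant quantity
\[
 \OO_I(u)\coloneqq\int_{\R^3}
 \iint_{\substack{t,s\in I\\|t-s|\le|x|^2}}
 \frac{|u(t,x)-u(s,x)|^2}{|x|^6}\dd t\dd s\dd x.
\]
It vanishes exactly when $u$ is independent of time on $I$.

\begin{proposition}[Oscillation estimate]\label{prop:morawetz}
Let $u$ be a radial solution of \eqref{eq:nls} on a compact interval $I$,
with $\sup_I\|\nabla u(t)\|_2\le B$. Suppose that
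\begin{equation}\label{eq:amplitude}
 |u(t,x)|\le\alpha|x|^{-\frac12}+K\qquad(t\in I,\ x\ne0)
\end{equation}
for some $0<\alpha<12^{\frac14}=2\|W\|_*$ and $K\ge0$. Then
\[
 \OO_I(u)\le C(B,\alpha)\bigl(1+K^4|I|\bigr).
\]
\end{proposition}

We will take $K=0$ for global solutions. For blowup solutions, the term
$K$ accommodates an arbitrarily large profile $u^*$.

\subsection{The multiplier identity}\label{subsec:identity}
Let $V\in H^2(0,\infty)$ satisfy $|V|\lesssim r^{\frac12}$, and set
\begin{equation}\label{eq:densities}
 \rho\coloneqq|V|^2,\qquad p\coloneqq\Imn(\bar VV_r),\qquad
 H\coloneqq\ii\bigl(V_{rr}+f(V)\bigr).
\end{equation}
Then $p$ is bounded, $p(0)=0$, and
\begin{equation}\label{eq:pr}
 p_r=-\Ren(\bar VH),\qquad |p_r|\le\rho^{\frac12}|H|.
\end{equation}
In particular, $\int r^{-1}p_r^2\dd r<\infty$ and $p=o(r)$ at zero.
Integration by parts and Cauchy--Schwarz give
\begin{equation}\label{eq:hardy-p}
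 \int_0^\infty\frac{p\,p_r}{r^2}\dd r=\int_0^\infty\frac{p^2}{r^3}\dd r
 \le\int_0^\infty\frac{p_r^2}{r}\dd r\lesssim\int_0^\infty|H|^2\dd r.
\end{equation}
Define the principal form by
\[
 \BB(V)\coloneqq\int_0^\infty\Bigl(|H|^2+\frac{4\rho\,p\,p_r}{r^3}\Bigr)\dd r.
\]

\begin{definition}
A smooth function $V$ on $\R\times(0,\infty)$ is \emph{admissible} if
$|V|\lesssim r^{\frac12}$, the functions $V$, $V_t$, $rV_{tr}$, $V_{rr}$,
$f(V)$ belong to $L^2(\dd t\dd r)$, and $\widehat V(\tau,\cdot)$ has
bounded support for almost every $\tau$.
\end{definition}

For such a function we use \eqref{eq:densities} at almost every time, and
write
\[
 \EE\coloneqq\ii V_t+V_{rr}+f(V),\qquad
 \cS\coloneqq r\partial_r-\tfrac12.
\]
Thus $H=V_t+\ii\EE$.

\begin{lemma}\label{lem:identity}
Every admissible $V$ satisfies
\begin{equation}\label{eq:identity}
 \|V_t\|^2-2\iint\frac{\rho\,\rho_t\,p}{r^3}\dd r\dd t
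 =-\langle\EE,\ii\cS V_t\rangle.
\end{equation}
Consequently,
\begin{equation}\label{eq:B-upper}
 \int_\R\BB(V(t))\dd t
 \lesssim\|\EE\|\bigl(\|V_t\|+\|rV_{tr}\|+\|\EE\|\bigr).
\end{equation}
\end{lemma}
\begin{proof}
\emph{Step 1: The linear terms.}
For almost every $\tau$, the function $w=\widehat V(\tau,\cdot)$ lies in
$H^2(0,\infty)$, vanishes at zero, and has bounded support. Integration by
parts gives
\[
 \Ren\int_0^\infty w\,\overline{\cS w}\dd r=-\int_0^\infty|w|^2\dd r,
 \qquad
 \Ren\int_0^\infty w_{rr}\,\overline{\cS w}\dd r=0.
\]
By Plancherel's theorem,
$\langle\ii V_t,\ii\cS V_t\rangle=-\|V_t\|^2$ and
$\langle V_{rr},\ii\cS V_t\rangle=0$.

\emph{Step 2: The nonlinear term.}
Put $q=\Imn(\bar VV_t)$. Direct differentiation gives
\[
 2\Imn(\bar VV_{tr})=q_r+p_t,\qquad
 \rho\,(q_r-p_t)=\rho_rq-\rho_tp.
\]
The first relation yields
\[
 \Ren\bigl(f(V)\,\overline{\ii\cS V_t}\bigr)
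 =-\frac{\rho^2(rq_r-q)}{2r^4}-\frac{\rho^2p_t}{2r^3}.
\]
Using the second relation to eliminate $\rho_rq$, we find
\begin{align*}
 \partial_r\Bigl(\frac{\rho^2q}{r^3}\Bigr)
 &=\frac{3\rho^2(rq_r-q)}{r^4}-\frac{2\rho^2p_t}{r^3}
   +\frac{2\rho\rho_tp}{r^3},\\
 \partial_t\Bigl(\frac{\rho^2p}{r^3}\Bigr)
 &=\frac{\rho^2p_t}{r^3}+\frac{2\rho\rho_tp}{r^3}.
\end{align*}
Therefore
\begin{equation}\label{eq:divergence}
 \Ren\bigl(f(V)\,\overline{\ii\cS V_t}\bigr)
 =\frac{2\rho\rho_tp}{r^3}
  -\frac16\partial_r\Bigl(\frac{\rho^2q}{r^3}\Bigr)
  -\frac56\partial_t\Bigl(\frac{\rho^2p}{r^3}\Bigr).
\end{equation}

By \eqref{eq:hardy-p}, $r^{-\frac32}p\in L^2(\dd t\dd r)$. Hence the
left-hand side of \eqref{eq:divergence} and the first term on its right are
integrable. Multiply \eqref{eq:divergence} by $\varphi(t/T)\zeta_\eps(r)$,
where $\zeta_\eps(r)=\varphi(\eps r)-\varphi(r/\eps)$, and integrate. For
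fixed $\eps$, the time derivative contributes $O(T^{-\frac12})$. Since
$r^{-3}\rho^2|q|\le r|f(V)||V_t|$, the radial derivative contributes at most
a constant times the integral of $|f(V)||V_t|$ over
$\{r\le2\eps\}\cup\{r\ge\eps^{-1}\}$. Letting $T\to\infty$ and then
$\eps\to0$ gives
$\langle f(V),\ii\cS V_t\rangle=2\iint r^{-3}\rho\rho_tp$.
Together with Step~1, this proves \eqref{eq:identity}.

\emph{Step 3: The continuity equation.}
By \eqref{eq:pr}, $\rho_t=-2p_r+2\Imn(\bar V\EE)$. Substitute this into
\eqref{eq:identity}. The term containing $\Imn(\bar V\EE)$ is
$O(\|r^{-\frac32}p\|\|\EE\|)=O(\|H\|\|\EE\|)$. Since $H=V_t+\ii\EE$,
we obtain \eqref{eq:B-upper}.
\end{proof}

\section{Coercivity of the principal form}\label{sec:coercivity}
The next estimate is the only source of the amplitude restriction. It
holds at a fixed time and does not involve the shape or the number of the
bubbles.

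\begin{proposition}\label{prop:coercivity}
Let $V\in H^2(0,\infty)$ satisfy $|V|\lesssim r^{\frac12}$. Suppose that
$|V|\le\alpha_1r^{\frac12}$ for $r<\delta$, where $\alpha_1>0$ and
$0<\delta\le\infty$. Then
\[
 \BB(V)\ge\Bigl(1-\frac{\alpha_1^4}{12}\Bigr)\int_0^\infty|H|^2\dd r
          -C_{\alpha_1}\int_\delta^\infty|H|^2\dd r.
\]
\end{proposition}
\begin{proof}
Put $z=\rho/r$ and $\beta=\frac34\alpha_1^2$. The equality in
\eqref{eq:hardy-p} gives
\[
 \int_0^\infty\frac{4\rho\,p\,p_r}{r^3}\dd r
 =\int_0^\infty\Bigl(\frac{4(z-\beta)p\,p_r}{r^2}
                    +\frac{4\beta p^2}{r^3}\Bigr)\dd r.
\]
By \eqref{eq:pr} and Young's inequality,
\[
 \frac{4|z-\beta||p\,p_r|}{r^2}
 \le4|z-\beta|z^{\frac12}\frac{|p|}{r^{3/2}}|H|
 \le\frac{4\beta p^2}{r^3}+\frac{z(z-\beta)^2}{\beta}|H|^2.
\]
It follows that
\[
 \BB(V)\ge\int_0^\infty\Bigl(1-\frac{z(z-\beta)^2}{\beta}\Bigr)|H|^2\dd r.
\]
For $r<\delta$ we have $0\le z\le\frac43\beta$. The factorization
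\[
 \tfrac4{27}\beta^3-z(z-\beta)^2
 =\bigl(\tfrac43\beta-z\bigr)\bigl(z-\tfrac13\beta\bigr)^2
\]
then gives $\beta^{-1}z(z-\beta)^2\le\frac4{27}\beta^2=\frac{\alpha_1^4}{12}$.
For $r\ge\delta$, use the boundedness of $z$.
\end{proof}

\section{High time frequencies}\label{sec:high}
We begin the proof of Proposition~\ref{prop:morawetz}. Write $I=[t_0,t_1]$
and approximate $u(t_0)$ in $\dot H^1$ by radial Schwartz functions. By
continuous dependence and \eqref{eq:strauss}, the corresponding solutions
satisfy the hypotheses after an arbitrarily small increase of $B$ and
$\alpha$. Fatou's lemma allows passage to the limit in $\OO_I$. We may
therefore assume, here and in Section~\ref{sec:errors}, that $u$ is a
Schwartz solution. No constant will depend on its higher norms.

\subsection{Extension by the heat flow}
To take Fourier transforms in time, extend $u$ by
\[
 u(t)\coloneqq e^{(t_0-t)\Delta}u(t_0)\quad(t<t_0),\qquad
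 u(t)\coloneqq e^{(t-t_1)\Delta}u(t_1)\quad(t>t_1).
\]
Since $|x|^{-\frac12}$ is superharmonic in $\R^3$, the bound
\eqref{eq:amplitude} now holds for every $t\in\R$. The extension is
bounded in $\dot H^1$ and Lipschitz in $\dot H^{-1}$, so \eqref{eq:basic}
and \eqref{eq:holder} also persist. Define
\begin{equation}\label{eq:g}
 g\coloneqq\ii v_t+v_{rr}+f(v).
\end{equation}
This function vanishes for $t\in I$. The energy identity for the heat
equation and the inequality
$\|u\|_{10}^{10}\lesssim\|\nabla u\|_2^8\|\Delta u\|_2^2$ give
\begin{equation}\label{eq:g-bound}
 \|1_{\R\setminus I}v_t\|+\|g\|\lesssim1.
\end{equation}
The heat flow of a Schwartz function is $O(|t|^{-\frac34})$ in
$L^2(\R^3)$. Thus $v$, $v_t$, $v_{rr}$, and $f(v)$ all belong to
$L^2(\dd t\dd r)$.

Let $\Lambda\ge1$ be a large parameter. Set
\[
 \kappa\coloneqq r^2|\tau|,\qquad
 m\coloneqq\min\{\kappa,\Lambda^{\frac23}\kappa^{\frac13}\},\qquad
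 [w]\coloneqq\|m\widehat w\|,
\]
and introduce the two quantities
\begin{equation}\label{eq:XY}
 X\coloneqq[r^{-2}v],\qquad
 Y\coloneqq\|1_{\{\kappa\ge\Lambda\}}r^{-2}m\widehat v\|.
\end{equation}
They are finite, since $r^{-2}m\le|\tau|$. Equality holds for
$\kappa\le\Lambda$, so $X$ measures $v_t$ in that region. Any exponent in
$(\frac14,\frac12)$ could replace $\frac13$. The lower bound is needed for
Hardy's inequality below, and the upper bound permits sharp cutoffs in
time. Write $\vin\coloneqq1_I(t)v$ and $\vout\coloneqq v-\vin$.

\begin{lemma}\label{lem:composition}
We have
\[
 [f(v)]\lesssim X,\qquad [r^{-2}\vout]\lesssim\Lambda^{\frac12},\qquad
 [f(\vin)]\lesssim X+\Lambda^{\frac12}.
\]
\end{lemma}
\begin{proof}
For real $y$,
$\int_0^1|e^{\ii sy}-1|^2s^{-\frac53}\dd s\sim\min\{y^2,|y|^{\frac23}\}$.
Plancherel's theorem therefore gives, with absolute constants,
\begin{equation}\label{eq:differences}
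 [w]^2\sim\Lambda^2\int_0^\infty\!\!\int_0^1
 \Bigl\|w\Bigl(\cdot+\frac{sr^2}{\Lambda},r\Bigr)-w(\cdot,r)\Bigr\|_{L^2_t}^2
 \frac{\dd s}{s^{5/3}}\dd r.
\end{equation}
Whenever $|a|+|b|\lesssim r^{\frac12}$,
\begin{equation}\label{eq:lipschitz}
 |f(a)-f(b)|\lesssim r^{-2}|a-b|.
\end{equation}
Hence $[f(v)]\lesssim X$ and
$[f(\vin)]\lesssim[r^{-2}\vin]\le X+[r^{-2}\vout]$.

The time derivative of $\vout$ consists of $1_{\R\setminus I}v_t$ and two
point masses. For $\sigma>0$, it follows that
\[
 \|\vout(\cdot+\sigma,r)-\vout(\cdot,r)\|_{L^2_t}
 \le\sigma\|v_t(\cdot,r)\|_{L^2(\R\setminus I)}
    +\sigma^{\frac12}\bigl(|v(t_0,r)|+|v(t_1,r)|\bigr).
\]
Substitution into \eqref{eq:differences}, together with \eqref{eq:basic}
and \eqref{eq:g-bound}, gives $[r^{-2}\vout]^2\lesssim1+\Lambda$.
\end{proof}

\subsection{The high-frequency bound}
At time frequency $\tau$, equation \eqref{eq:g} reads
\begin{equation}\label{eq:ode}
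 \widehat v_{rr}-\tau\widehat v=\widehat g-\widehat{f(v)}.
\end{equation}
It is elliptic for $\tau>0$. For $\tau<0$ it has oscillating solutions,
whose sizes are determined by $v(t_0)$ and $v(t_1)$.

\begin{proposition}\label{prop:high}
For every $\Lambda\ge1$,
\begin{equation}\label{eq:high}
 Y\le C_\Lambda+C\Lambda^{-\frac12}X.
\end{equation}
The constants are independent of $I$ and $K$.
\end{proposition}
\begin{proof}
Put $k=|\tau|^{\frac12}$ and $r_0=\Lambda^{\frac12}/k$. The region
$\kappa\ge\Lambda$ is then $r\ge r_0$, and
$m=\Lambda^{\frac23}(kr)^{\frac23}$ there.

\emph{Step 1: Positive frequencies.}
Let $\tau=k^2$, and set
\[
 \eta(r)=\bigl(1-\varphi(2r/r_0)\bigr)\,r^{-2}\Lambda^{\frac23}(kr)^{\frac23}.
\]
This weight equals $r^{-2}m$ for $r\ge r_0$ and vanishes for
$r\le\frac{r_0}2$. On its support,
\[
 k^{-1}|\eta'|\lesssim\Lambda^{-\frac12}r^{-2}m,\qquad
 k^{-2}\eta\lesssim\frac m\kappa\lesssim\min\{1,\Lambda^{-1}m\}.
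\]
Testing \eqref{eq:ode} against $\eta^2\widehat v$ gives, with norms in
$L^2(\dd r)$,
\[
 \|(\eta\widehat v)_r\|_2^2+k^2\|\eta\widehat v\|_2^2
 =\|\eta'\widehat v\|_2^2
  +\Ren\int\eta^2\bigl(\widehat{f(v)}-\widehat g\bigr)\overline{\widehat v}\dd r.
\]
Consequently,
\[
 \|\eta\widehat v\|_2\lesssim\Lambda^{-\frac12}\|r^{-2}m\widehat v\|_2
 +\Lambda^{-1}\|m\widehat{f(v)}\|_2+\|\widehat g\|_2.
\]
Take the $L^2$ norm in $\tau$. By Lemma~\ref{lem:composition} and
\eqref{eq:g-bound}, the positive frequencies contribute
$O(1+\Lambda^{-\frac12}X)$ to $Y$.

\emph{Step 2: Negative frequencies.}
By Lemma~\ref{lem:composition}, we may replace $v$ by $\vin$. Let
$\tau=-k^2$, and write $w$ and $b$ for the Fourier transforms of $\vin$ and
$f(\vin)$ at $\tau$. Both decay rapidly in $r$, and
\[
 w_{rr}+k^2w=-b+\frac{\ii}{\sqrt{2\pi}}
 \bigl(e^{\ii k^2t_0}v(t_0)-e^{\ii k^2t_1}v(t_1)\bigr).
\]
Thus $w(r)$ is the integral over $s\in(r,\infty)$ of the right-hand side
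against $k^{-1}\sin k(s-r)$. For $\phi=v(t_0)$ or $\phi=v(t_1)$,
\[
 \int_r^\infty\frac{\sin k(s-r)}{k}\phi(s)\dd s
 =\frac1{k^2}\Bigl(\phi(r)+\int_r^\infty\cos k(s-r)\,\phi'(s)\dd s\Bigr).
\]
Write the last integral as the difference of the integrals over
$(0,\infty)$ and $(0,r)$. We obtain
\begin{equation}\label{eq:volterra}
 |w(r)|\lesssim\frac1k\int_r^\infty|b(s)|\dd s+\frac{A(k)+rM(r)}{k^2},
\end{equation}
where, summing over the two choices of $\phi$,
\[
 A(k)=\sum_{\phi,\pm}\Bigl|\int_0^\infty e^{\pm\ii ks}\phi'(s)\dd s\Bigr|,
 \qquad M(r)=\sum_\phi\frac1r\int_0^r|\phi'(s)|\dd s.
\]
Plancherel's theorem and Hardy's inequality give
$\|A\|_{L^2_k}+\|M\|_{L^2_r}\lesssim1$. Since $|\dd\tau|=2k\dd k$, the second
term of \eqref{eq:volterra} contributes to $Y^2$ at most
\[
 C\Lambda^{\frac43}\iint_{kr\ge1}r^{-\frac83}k^{-\frac53}
   \bigl(A(k)^2+r^2M(r)^2\bigr)\dd k\dd r\lesssim\Lambda^{\frac43}.
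\]

For the first term, use $(kr)^{-1}\le\Lambda^{-\frac12}$ and Hardy's
inequality in the form
\[
 \int_{r_0}^\infty r^{-\frac23}\Bigl(\int_r^\infty|b|\dd s\Bigr)^2\dd r
 \lesssim\int_{r_0}^\infty s^{\frac43}|b|^2\dd s.
\]
They give
\[
 \Bigl\|\frac{m}{kr^2}\int_r^\infty|b|\dd s\Bigr\|_{L^2(r_0,\infty)}
 \lesssim\Lambda^{-\frac12}\|mb\|_{L^2(r_0,\infty)}.
\]
The $L^2$ norm in $\tau$ of the right-hand side is at most
$\Lambda^{-\frac12}[f(\vin)]\lesssim1+\Lambda^{-\frac12}X$. This proves
\eqref{eq:high}.
\end{proof}

\section{Truncation errors and the oscillation estimate}\label{sec:errors}
We now define the function to which Lemma~\ref{lem:identity} is applied.
Set $\Phi(\tau,r)\coloneqq\varphi(r^2\tau/\Lambda)$ and
$\widehat V\coloneqq\Phi\widehat v$. Equivalently,
\[
 V(t,r)=\int_\R\check\varphi(s)\,v\Bigl(t-\frac{sr^2}{\Lambda},r\Bigr)\dd s,
\]
where $\check\varphi$ is a fixed Schwartz function of integral one. The
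function $V$ is smooth for $r>0$, and \eqref{eq:holder} gives
\begin{equation}\label{eq:V-close}
 |V(t,r)-v(t,r)|\lesssim\Lambda^{-\frac14}r^{\frac12}.
\end{equation}
Since $\Phi=1$ for $\kappa\le\Lambda$ and $\Phi=0$ for $\kappa\ge2\Lambda$,
\begin{equation}\label{eq:X-V}
 \|V_t\|\lesssim X,\qquad X\le\|V_t\|+Y.
\end{equation}
Let $\EE$ and $H$ be associated with $V$ as in
Subsection~\ref{subsec:identity}.

\begin{proposition}\label{prop:errors}
The function $V$ is admissible, and
\begin{equation}\label{eq:errors}
 \|\EE\|\le C_\Lambda+C\Lambda^{-1}X,\qquad
 \|rV_{tr}\|\le C_\Lambda+C\Lambda^{\frac12}X.
\end{equation}
For every $\delta>0$, we also have
\begin{equation}\label{eq:far}
 \|1_{\{r\ge\delta\}}V_t\|^2\le C_\Lambda\bigl(1+|I|\delta^{-2}\bigr).
\end{equation}
\end{proposition}
\begin{proof}
\emph{Step 1: Radial derivatives.}
On an interval $[R,\sqrt2R]$, the interpolation inequality
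\[
 \|w_r\|_2\lesssim\Lambda^{\frac12}R^{-1}\|w\|_2
                +\Lambda^{-\frac12}R\|w_{rr}\|_2
\]
holds with an absolute constant. Apply it to $\widehat v(\tau,\cdot)$ on an
interval where $\kappa\le2\Lambda$, and use \eqref{eq:ode}. On that
interval,
\begin{equation}\label{eq:interpolation}
 \|r\tau\widehat v_r\|_2\lesssim\Lambda^{\frac12}\|\tau\widehat v\|_2
 +\Lambda^{-\frac12}\|\kappa\widehat{f(v)}\|_2+\Lambda^{\frac12}\|\widehat g\|_2.
\end{equation}
For each $\tau\ne0$, the region $\kappa\le2\Lambda$ is a union of such
intervals with disjoint interiors, and $m\sim\kappa$ there. Summing the
squares and integrating in $\tau$ gives
\[
 \|1_{\{\kappa\le2\Lambda\}}r\tau\widehat v_r\|\lesssim\Lambda^{\frac12}(X+1).
\]
Since $|r\Phi_r|\lesssim1$, this proves the second bound in
\eqref{eq:errors}. The region $\Lambda\le\kappa\le2\Lambda$ is a single one
of these intervals. On it, $r^{-1}\sim\Lambda^{-1}r|\tau|$, so
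\eqref{eq:interpolation} and \eqref{eq:high} give
\begin{equation}\label{eq:transition}
 \|1_{\{\Lambda\le\kappa\le2\Lambda\}}r^{-1}\widehat v_r\|
 \lesssim\Lambda^{-\frac12}Y+\Lambda^{-\frac32}X+1
 \le C_\Lambda+C\Lambda^{-1}X.
\end{equation}

\emph{Step 2: The source.}
By \eqref{eq:ode},
\[
 \widehat\EE=\Phi\widehat g+2\Phi_r\widehat v_r+\Phi_{rr}\widehat v
 +(1-\Phi)\widehat{f(v)}+\bigl(f(V)-f(v)\bigr)^{\wedge}.
\]
The first term is bounded by \eqref{eq:g-bound}. The derivatives of $\Phi$
are supported in $\Lambda\le\kappa\le2\Lambda$ and satisfy
$|\Phi_r|\lesssim r^{-1}$, $|\Phi_{rr}|\lesssim r^{-2}$. The second term is
therefore controlled by \eqref{eq:transition}. On $\{\kappa\ge\Lambda\}$ we
have $m\ge\Lambda$. Using \eqref{eq:lipschitz} for the last term, we bound
the remaining three terms by
\[
 C\|1_{\{\kappa\ge\Lambda\}}r^{-2}\widehat v\|
 +\|1_{\{\kappa\ge\Lambda\}}\widehat{f(v)}\|\lesssim\Lambda^{-1}X.
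\]
This proves \eqref{eq:errors}. It also shows that $f(V)$, and hence
$V_{rr}=\EE-\ii V_t-f(V)$, is square integrable. The other conditions for
admissibility follow from the definition of $V$.

\emph{Step 3: Large radii.}
Split $v=\vin+\vout$. Since $|\tau|\Phi\lesssim r^{-2}\min\{m,\Lambda\}$,
\[
 \|1_{\{r\ge\delta\}}V_t\|
 \lesssim[r^{-2}\vout]+\Lambda\|1_{\{r\ge\delta\}}r^{-2}\vin\|
 \lesssim\Lambda^{\frac12}+\Lambda|I|^{\frac12}\delta^{-1},
\]
by Lemma~\ref{lem:composition} and \eqref{eq:basic}.
\end{proof}

The product of the coefficients of $X$ in \eqref{eq:errors} is
$O(\Lambda^{-\frac12})$. This is what allows the errors to be absorbed.

\begin{proof}[Proof of Proposition~\ref{prop:morawetz}]
Set $\alpha_1=\frac12(\alpha+12^{\frac14})$. Define $\delta$ by
$K\delta^{\frac12}=\frac12(\alpha_1-\alpha)$, with $\delta=\infty$ if
$K=0$. For $\Lambda$ sufficiently large in terms of $B$ and $\alpha$,
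\eqref{eq:amplitude} and \eqref{eq:V-close} give
\[
 |V(t,r)|\le\alpha_1r^{\frac12}\qquad(t\in\R,\ r<\delta).
\]
Integrate Proposition~\ref{prop:coercivity} in time and use
\eqref{eq:B-upper}. Since $\alpha_1^4<12$ and $H=V_t+\ii\EE$,
\[
 \|V_t\|^2\lesssim\|\EE\|\bigl(\|V_t\|+\|rV_{tr}\|+\|\EE\|\bigr)
                +\|1_{\{r\ge\delta\}}V_t\|^2.
\]
Now insert \eqref{eq:high}, \eqref{eq:X-V}, \eqref{eq:errors}, and
\eqref{eq:far}. As $\delta^{-2}\lesssim K^4$, the result is
\[
 X^2\le C_\Lambda\bigl(1+K^4|I|\bigr)+C_\Lambda X+C\Lambda^{-\frac12}X^2.
\]
Fix $\Lambda=\Lambda(B,\alpha)$ so that also $C\Lambda^{-\frac12}\le\frac12$.
Because $X$ is finite, we conclude that $X^2\lesssim1+K^4|I|$. Finally,
Plancherel's theorem gives
\[
 \OO_I(u)\le4\pi\iint r^{-6}|\widehat v|^2
   \int_{|\sigma|\le r^2}|e^{\ii\sigma\tau}-1|^2\dd\sigma\dd\tau\dd r
 \lesssim\|r^{-2}\min\{\kappa,1\}\widehat v\|^2\le X^2.
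 \qedhere
\]
\end{proof}

\section{The soliton resolution}\label{sec:resolution}
We return to a radial solution on $[0,T_+)$ satisfying \eqref{eq:bounded},
and write $h=u-\ul$ as before. Until the final proofs, we assume only that
$\OO_{[t_*,T_+)}(u)<\infty$ for some $t_*<T_+$. By dominated convergence,
this implies
\begin{equation}\label{eq:O-tail}
 \lim_{t\to T_+}\OO_{[t,T_+)}(u)=0.
\end{equation}
If $T_+<\infty$, we set $u(T_+)=u^*$. This is the weak limit of $u(t)$, so
\eqref{eq:holder} holds up to $T_+$.

\subsection{Limiting profiles}
Weak convergence of radial functions in $\dot H^1$ implies locally uniform
convergence away from the origin. We use this fact without further comment.

\begin{lemma}\label{lem:limits}
Let $t_n\to T_+$ and $\ell_n=\ell(t_n)$.
\begin{enumerate}
\item[(a)] If $\lambda_n/\ell_n\to0$, then a subsequence of
$\lambda_n^{1/2}u(t_n,\lambda_n\,\cdot)$ converges weakly in $\dot H^1$ to
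zero or to a ground state.
\item[(b)] Put $s_n=0$ if $T_+=\infty$, and $s_n=t_n$ otherwise. Then
\[
 u_n(s,x)\coloneqq\ell_n^{\frac12}u(s_n+\ell_n^2s,\ell_nx)
\]
tends to zero locally uniformly on $[0,1]\times(\R^3\setminus\{0\})$.
\end{enumerate}
\end{lemma}
\begin{proof}
In case (a), consider $\lambda_n^{1/2}u(t_n+\lambda_n^2s,\lambda_nx)$ for
$0\le s\le1$. The bounds \eqref{eq:basic} and \eqref{eq:holder} are
invariant under scaling. In either case, the Arzel\`a--Ascoli theorem gives
a subsequence converging locally uniformly to a continuous function $U$ on
$[0,1]\times(\R^3\setminus\{0\})$. By \eqref{eq:O-tail} and Fatou's lemma,
$\OO_{[\sigma,1]}(U)=0$ for every $\sigma>0$. Hence $U$ is independent of
$s$.

In case (b), $u_n(0)$ is a rescaling of $u_0$ by $\ell_n\to\infty$ if
$T_+=\infty$, and $u_n(1)$ is a rescaling of $u^*$ by $\ell_n\to0$
otherwise. These tend weakly to zero, so $U=0$.

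In case (a), the nonlinearities are dominated by the locally integrable
function $C|x|^{-\frac52}$. Thus $U\in\dot H^1$ is a radial distributional
solution of $-\Delta U=|U|^4U$. Its real and imaginary parts solve a linear
equation with potential $|U|^4\in L^{\frac32}$. By the Brezis--Kato theorem
\cite{BK}, $U$ belongs to $L^q_{\rm loc}$ for all $q<\infty$, and is
therefore smooth. A smooth radial solution is determined by its value at
the origin. Consequently $U=0$ or $U=e^{\ii\theta}W_\lambda$, where
$U(0)=e^{\ii\theta}\lambda^{-\frac12}$.
\end{proof}

\subsection{The self-similar and exterior regions}

\begin{proposition}\label{prop:exterior}
For every $\eps>0$, as $t\to T_+$,
\[
 \int_{|x|\ge\eps\ell(t)}\bigl(|\nabla h(t)|^2+|h(t)|^6\bigr)\dd x
 +\sup_{|x|\ge\eps\ell(t)}|x|^{\frac12}|h(t)|\longrightarrow0.
\]
\end{proposition}
\begin{proof}
It suffices to treat the gradient. The other terms then follow from
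\eqref{eq:strauss} and from Sobolev's inequality, after extending $h$ by a
constant inside the ball. Put $R=\eps\ell(t)$ and $w=rh$. By
Lemma~\ref{lem:limits}(b) and \eqref{eq:lin-small}, $R|h(t,R)|^2\to0$. In
view of \eqref{eq:strauss}, it remains to prove that
$\|w_r(t)\|_{L^2(R,\infty)}\to0$. Fix $\Gamma\ge\eps^{-1}$ and set
$N_0=\Gamma/\ell(t)$.

\emph{Step 1: High frequencies.}
Let $N=2^jN_0$ with $j\ge1$, and put $\phi=r(u_0-u_+)$. Use the second
formula in \eqref{eq:duhamel} for $P_N^+w$ and the first for $P_N^-w$.
Lemma~\ref{lem:inout} and weak lower semicontinuity give
\[
 \|\partial_rP_N^+w(t)\|_{L^2(R,\infty)}
 +\|\partial_rP_N^-(w(t)-e^{\ii t\partial_r^2}\phi)\|_{L^2(R,\infty)}
 \lesssim\int_0^\infty\frac{\dd s}{(R+Ns)^2}=\frac1{NR}.
\]
The sum of these bounds over $N$ is $O((\eps\Gamma)^{-1})$. Moreover,
\[
 \Bigl\|\partial_r\sum_{N>N_0}P_N^-e^{\ii t\partial_r^2}\phi
 \Bigr\|_{L^2(0,\infty)}\longrightarrow0.
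\]
For $T_+<\infty$, this holds because $N_0\to\infty$. For $T_+=\infty$, we
may assume by density that the spatial Fourier transform of $\phi$ is
smooth and compactly supported away from zero. For large $t$, the sum is
then the negative-frequency part of $e^{\ii t\partial_r^2}\phi$, whose phase
is nonstationary on $r>0$.

\emph{Step 2: Low frequencies.}
Let $t=t_n\to T_+$, and let $u_n$ be as in Lemma~\ref{lem:limits}(b). Use
the first formula in \eqref{eq:duhamel} if $T_+=\infty$, and the second
otherwise. In the first case $N_0\to0$, so the free term is negligible.
After rescaling, both cases give
\[
 \|\nabla P_{\le N_0}h(t_n)\|_2
 \le o(1)+\int_0^1\|\nabla P_{\le\Gamma}F(u_n(s))\|_2\dd s.
\]
The functions $F(u_n)$ tend to zero pointwise and are dominated by
$C|x|^{-\frac52}$, which lies in $L^1(|x|\le1)$ and in $L^2(|x|\ge1)$.
Since $\nabla P_{\le\Gamma}$ maps $L^1+L^2$ to $L^2$, the integral tends to
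zero by dominated convergence.

We have proved that
$\limsup_{t\to T_+}\|w_r(t)\|_{L^2(R,\infty)}\lesssim(\eps\Gamma)^{-1}$.
Let $\Gamma\to\infty$.
\end{proof}

\subsection{Completion of the proof}

\begin{proposition}\label{prop:resolution}
Assumptions \eqref{eq:bounded} and \eqref{eq:O-tail} imply statement
\textup{(ii)} of Theorem~\ref{thm:main}.
\end{proposition}
\begin{proof}
\emph{Step 1: Extraction of bubbles.}
Let $t_n\to T_+$. We claim that, along a subsequence,
\begin{equation}\label{eq:bubbles}
 \begin{gathered}
 h(t_n)=\sum_{j=1}^Je^{\ii\theta_j}W_{\lambda_{j,n}}+e_n,\qquad
 \lambda_{1,n}\ll\dots\ll\lambda_{J,n}\ll\ell(t_n),\\
 \|\nabla h(t_n)\|_2^2=JG+\|\nabla e_n\|_2^2+o(1),\qquad \|e_n\|_*\to0.
 \end{gathered}
\end{equation}
The argument is the standard one of Struwe \cite{Struwe}. Start with $J=0$.
Suppose that all of \eqref{eq:bubbles} holds except for its last assertion,
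and that $e_n$ tends weakly to zero when rescaled by each $\lambda_{j,n}$.
If $\|e_n\|_*\not\to0$, pass to a subsequence and choose radii $\mu_n$ with
$\mu_n^{1/2}|e_n(\mu_n)|\ge c>0$. Proposition~\ref{prop:exterior} gives
$\mu_n\ll\ell(t_n)$, and the induction hypothesis gives
$|\log(\mu_n/\lambda_{j,n})|\to\infty$ for each $j$. At scale $\mu_n$, the
previous bubbles and $\ul(t_n)$ therefore tend weakly to zero. By
Lemma~\ref{lem:limits}(a), the rescaled $e_n$ converge weakly, along a
subsequence, to a ground state. Subtract this bubble and reorder the
scales. This decreases $\|\nabla e_n\|_2^2$ by $G+o(1)$, so the procedure
terminates and proves \eqref{eq:bubbles}.

\emph{Step 2: The number of bubbles.}
By \eqref{eq:star}, $\|e_n\|_6\to0$. Separation of the scales then gives
$\|h(t_n)\|_6^6\to JG$. Since $t_n$ was arbitrary, the distance from the
continuous function $\|h(t)\|_6^6$ to $\{0,G,2G,\dots\}$ tends to zero.
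Hence $J$ is the same for all sequences, and $\|h(t)\|_6^6\to JG$.

By \eqref{eq:lin-small} and Proposition~\ref{prop:exterior}, $\ul$ is
negligible for $|x|\le\ell(t)$ and $h$ is negligible for $|x|\ge\ell(t)$.
Thus
\[
 E(u)=E(h(t))+E(\ul(t))+o(1).
\]
The term $E(\ul(t))$ converges to $E(u^*)$ if $T_+<\infty$, and to
$\frac12\|\nabla u_+\|_2^2$ otherwise. It follows that the limit
\[
 \sigma\coloneqq\lim_{t\to T_+}\bigl(\|\nabla h(t)\|_2^2-\|h(t)\|_6^6\bigr)
\]
exists. In every decomposition \eqref{eq:bubbles}, we have
$\|\nabla e_n\|_2^2\to\sigma$.

\emph{Step 3: The remainder.}
Fix $\eps>0$, let $T$ be close to $T_+$, and put $R=\eps\ell(T)$. The
function
\[
 M_R(t)\coloneqq\Imn\int\varphi(|x|/R)\,\bar u\,x\cdot\nabla u\dd x
\]
is $O(R^2)$ by Hardy's inequality. The localized virial identity
\cite[Section~4]{KM} states that
\[
 M_R'(t)=2\int_{|x|\le R}\bigl(|\nabla u|^2-|u|^6\bigr)\dd x
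 +O\Bigl(\int_{R\le|x|\le2R}\Bigl(|\nabla u|^2+\frac{|u|^2}{|x|^2}+|u|^6\Bigr)
 \dd x\Bigr).
\]
On $[T,T+\frac12\ell(T)^2]$ we have $\ell(t)\sim\ell(T)$. By
\eqref{eq:lin-small}, Proposition~\ref{prop:exterior}, and H\"older's
inequality, $M_R'=2\sigma+o(1)$ uniformly on this interval as $T\to T_+$.
Integrating and dividing by $\ell(T)^2$ gives $\sigma\lesssim\eps^2$.
Therefore $\sigma=0$.

\emph{Step 4: The parameters.}
Every sequence $t_n\to T_+$ now has a subsequence satisfying
\eqref{eq:bubbles} with $e_n\to0$ in $\dot H^1$. Hence the infimum over
$(\theta_j,\lambda_j)$ of the expression in \eqref{eq:resolution} tends to
zero. Choose an increasing sequence $s_k\to T_+$ such that $h$ and
$\log\ell$ vary by $o(1)$ on $[s_k,s_{k+1}]$, the former in $\dot H^1$.
Choose almost minimizing parameters at each $s_k$. Comparison of the weak
limits at each scale shows that $\log\lambda_j$ and $e^{\ii\theta_j}$
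change by $o(1)$ from $s_k$ to $s_{k+1}$. After adjusting the phases by
multiples of $2\pi$, linear interpolation of $\log\lambda_j$ and $\theta_j$
gives continuous parameters satisfying \eqref{eq:resolution}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
The weak limit exists by Proposition~\ref{prop:radiation}. Assume (i). If
$T_+=\infty$, then $\|\ul(t)\|_*\to0$, so \eqref{eq:amplitude} holds for all
large $t$ with $K=0$ and some $\alpha<2\|W\|_*$. If $T_+<\infty$, then
$\|\ul(t)-u^*\|_*\to0$. Approximating $u^*$ in $\dot H^1$ by bounded radial
functions gives $|u^*|\le\eta|x|^{-\frac12}+K_\eta$ for every $\eta>0$. Thus
\eqref{eq:amplitude} holds near $T_+$ with some $\alpha<2\|W\|_*$ and
$K<\infty$. In both cases, Proposition~\ref{prop:morawetz} and monotone
convergence give $\OO_{[t_*,T_+)}(u)<\infty$ for some $t_*$.
Proposition~\ref{prop:resolution} yields (ii).

Conversely, $|x|^{\frac12}W(x)$ vanishes at zero and at infinity. Hence (ii)
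and \eqref{eq:strauss} show that $\|u(t)-\ul(t)\|_*$ tends to $\|W\|_*$ if
$J\ge1$, and to zero if $J=0$. This implies (i).
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:main}]
In case (a), \eqref{eq:amplitude} holds near $T_+$ with $K=0$, and
Propositions~\ref{prop:morawetz} and~\ref{prop:resolution} apply. In case
(b), \eqref{eq:strauss} gives
\[
 \limsup_{t\to T_+}\|u(t)\|_*^2<\frac1{4\pi}\cdot\frac{32}{3\pi}G
 =2\sqrt3=(2\|W\|_*)^2.
\]
In case (c), the identity $\|\nabla u\|_2^2=2E(u)+\frac13\|u\|_6^6$ gives
$\limsup\|\nabla u(t)\|_2^2\le5G$. By \eqref{eq:star},
\[
 \limsup_{t\to T_+}\|u(t)\|_*^4\le\frac{5G}{2\pi}
 =\frac{15\sqrt3\pi}{8}<12.
\]
Thus both (b) and (c) imply (a).
\end{proof}

\end{document}
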